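\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Spec}{Spec}

\title[Prime polynomials in progressions]
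{Prime polynomials in progressions and\\ wild ramification at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Riemann hypothesis for $\FF_q(T)$ gives the expected number of irreducible
polynomials of degree $n$ in a residue class when the modulus has degree
somewhat below $n/2$. We show that $n/2$ can be replaced by $(1-\varepsilon)n$,
for every modulus and in every characteristic, once $q$ is large in terms of
$\varepsilon$. This was known for squarefree moduli. The main step is to control
the wild ramification that repeated factors of the modulus create along the
hyperplane at infinity of the residue class.
\end{abstract}

\maketitle

\section{Introduction}

For coprime monic polynomials $f_0,G\in\FF_q[T]$ with $\deg f_0=n$, and an
integer $N$ with $1\le N\le n-\deg G$, the associated \emph{progression of degree
$n$, modulus $G$ and dimension $N$} is the set
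\begin{equation}\label{eq_prog}
\cP=\{f_0+Gh \mid h\in\FF_q[T],\ \deg h<N\}.
\end{equation}
When $N=n-\deg G$, it consists of all monic polynomials of degree $n$ in a
residue class. When $G=1$, it is a short interval. The number $\pi(\cP)$ of
irreducible polynomials in $\cP$ is expected to be close to
$q^N|G|/(n\varphi(G))$, where $|G|=q^{\deg G}$ and $\varphi$ is Euler's function.
Weil's Riemann hypothesis confirms this when $N$ is somewhat larger than $n/2$.
By analogy with the conjectures of Elliott--Halberstam and Montgomery, one
expects the same to hold, for fixed $q$, throughout the range $N\ge\varepsilon n$.
For large $q$, Sawin \cite{Saw2} proved this for residue classes to
\emph{squarefree} moduli.

This paper treats arbitrary moduli. Our first result places no condition on $G$
or on the characteristic $p$ of $\FF_q$.

\begin{theorem}\label{thm_main}
For every prime power $q$ and every progression $\cP$ as in \eqref{eq_prog},
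\begin{equation}\label{eq_main}
\left|\pi(\cP)-\frac{|G|}{\varphi(G)}\cdot\frac{q^N}{n}\right|
\le 2^{31n}\,q^{(7N+3)/8}.
\end{equation}
\end{theorem}

We record two consequences. Write $\pi(n;G,a)$ for the number of monic
irreducible polynomials of degree $n$ congruent to $a$ modulo $G$. The first
consequence says that primes have level of distribution $1-\varepsilon$ to each
individual modulus.

\begin{corollary}\label{cor_level}
Let $0<\varepsilon<1$ and $q\ge 2^{500/\varepsilon}$. For every $n\geq 1$, every
monic $G$ with $\deg G\le(1-\varepsilon)n$, and every $a$ coprime to $G$,
\[
\left|\pi(n;G,a)-\frac{q^n}{n\varphi(G)}\right|
\le q^{3/8}\left(\frac{q^n}{|G|}\right)^{15/16}.
\]
In particular, the Elliott--Halberstam estimate of level $1-\varepsilon$ holds
with a power saving:
\[
\sum_{\deg G\le(1-\varepsilon)n}\ \max_{(a,G)=1}
\left|\pi(n;G,a)-\frac{q^n}{n\varphi(G)}\right|
\le n\,q^{3/8}\,q^{(1-\varepsilon/16)n}.
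\]
\end{corollary}

The second says that Linnik's exponent for $\FF_q[T]$ is $1+O(1/\log q)$. The
Riemann hypothesis gives the exponent $2$.

\begin{corollary}\label{cor_linnik}
Assume that $\eta:=256/\log_2q<1$. Then every invertible residue class modulo
any $G$ contains a monic irreducible polynomial of each degree
$n\ge(\deg G+3)/(1-\eta)$.
\end{corollary}

The same proof applies to the M\"obius function $\mu$ and to the $k$-fold divisor
function $\tau_k$.

\begin{theorem}\label{thm_other}
There are constants $C$ and $C_k$, the first absolute and the second depending
only on $k$, such that every progression \eqref{eq_prog} satisfies
\[
\Big|\sum_{f\in\cP}\mu(f)\Big|\le C^nq^{(7N+3)/8},\qquad
\Big|\sum_{f\in\cP}\tau_k(f)-\frac{q^{N-n}|G|}{\varphi(G)}\sum_{f}\tau_k(f)\Big|
\le C_k^n\,q^{(7N+3)/8}.
\]
The last sum is over all monic $f$ of degree $n$ coprime to $G$.
\end{theorem}

Let us describe the difficulty. A progression is an affine space, and we study
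the cover of it obtained by ordering the roots. Near the hyperplane at infinity
$\lambda=0$, these are the roots of $Gh+\lambda f_0$. If a root of $G$ has
multiplicity divisible by $p$, then the cover is wildly ramified along the whole
hyperplane, and its ramification varies with $f_0$. Each such root contributes a
parameter. There can be about $n/p$ of these parameters, far more than the $N$
coordinates available for absorbing them. We get around this by splitting the
wild part of the cover into Artin--Schreier characters. Each character depends
on the parameters through a single function, and an analysis of poles shows that
the critical locus of this function has codimension proportional to $N$. The
outcome is Theorem~\ref{thm_locus}.

\subsection{Comparison with earlier work}
For fixed $n$ and $q\to\infty$, Bank, Bary-Soroker and Rosenzweig \cite{BBR}
obtained the expected count in short intervals and in residue classes, with
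relative error $O_n(q^{-1/2})$. To keep $q$ fixed, one needs a saving
$q^{-\delta n}$ together with a constant that is at most exponential in $n$.

Sawin obtained nearly square-root savings in short intervals \cite{Saw1}, with a
constant which, for primes, grows faster than exponentially. For squarefree
moduli he obtained square-root savings with an exponential constant \cite{Saw2}.
For those moduli his estimate is stronger than \eqref{eq_main}. For arbitrary
moduli, the best previous result known to us is that of Sawin and Shusterman
\cite{SS}. When $q$ is a large power of an odd prime, it gives a level slightly
above $1/2$ for primes, and a level close to $1$ for $\mu$.

We take from \cite{Saw1,Saw2} the plan of working with the variety of ordered
roots and bounding the support of its vanishing cycles. This use of vanishing
cycles goes back to Katz's appendix to \cite{Hoo}. Lemma~\ref{lem_versal} is a
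versality statement of a classical kind, proved by Tougeron's method \cite{Tou}.
Our exponential constant comes from Bombieri's theorem \cite{Bom} and the
classical expression of $\mu$ as a Ramanujan sum. The new ingredient is the
treatment of wild ramification in Section~\ref{sec_locus}.

\section{Ordered roots. Local acyclicity. Weights}\label{sec_prelim}

Let $\kk$ be an algebraic closure of $\FF_q$. Sheaves are constructible
$\Ql$-sheaves with $\ell\ne p$, and we fix an isomorphism $\Ql\cong\mathbb C$.
The letter $Q$ denotes a power $q^m$. Implied constants may depend on $q$, $n$,
$N$ and $G$, but not on $m$.

Let $V_j$ be the space of binary forms of degree $j$. Put
\[
V=V_{N-1},\qquad M=n-N+1,
\]
so that $\dim V=N$. Let $g\in V_M$ be the form which dehomogenizes to $G$, and
let $D=\sum e_\alpha\,\alpha$ be its divisor on $\bP^1_\kk$. This divisor
contains the point $T=\infty$. Let $A\subset V_n$ be the open set of forms
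coprime to $g$. Up to scalars, the sets $a+gV(\FF_q)$ with $a\in A(\FF_q)$ are
exactly the progressions of degree $n$, modulus $G$ and dimension $N$.

Let $\varpi:(\bP^1)^n\to\bP(V_n)$ be the finite map which forgets the order of
$n$ points. Consider the morphism
\[
A\times\bP(V\oplus\bA^1)=A\times\bP^N\longrightarrow\bP(V_n),\qquad
(a,[h:\lambda])\longmapsto[gh+\lambda a].
\]
Pull back $\varpi_*\Ql$, restrict it to $\{\lambda\ne0\}$, and extend it by zero.
We denote the resulting sheaf on $A\times\bP^N$ by $\cG$, and the projection to
$A$ by $\pr$. The symmetric group $S_n$ acts on $\cG$.

For $\sigma\in S_n$ and a form $f$ over $\FF_Q$, let $t_\sigma(f)$ be the trace
of $\sigma\Fr_Q$ on the stalk of $\varpi_*\Ql$ at $[f]$. Counting fixed
orderings of the roots shows that, if $\sigma$ has cycle lengths
$n_1,\dots,n_s$, then
\[
t_\sigma=\Lambda_{n_1}*\cdots*\Lambda_{n_s}.
\]
Here $\Lambda_j$ is the von Mangoldt function restricted to degree $j$, and $*$
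is Dirichlet convolution. In the convolution algebra we have
$\tau_k=\exp(k\sum_j\Lambda_j/j)$ and $\mu=\exp(-\sum_j\Lambda_j/j)$. Hence, in
degree $n$, each of $\Lambda,\mu,\tau_k$ is a linear combination of the
$t_\sigma$ with coefficients independent of $Q$. The trace formula gives
\begin{equation}\label{eq_trace}
S_\sigma(a;Q):=\sum_{f\in a+gV(\FF_Q)}t_\sigma(f)
=\sum_i(-1)^i\Tr\big(\sigma\Fr_Q\mid (R^i\pr_*\cG)_a\big).
\end{equation}
By Deligne's theorem \cite[3.3.1]{Del}, the sheaf $R^i\pr_*\cG$ is mixed of
weights at most $i$.

\begin{lemma}\label{lem_variance}
The variance of $S_\sigma(a;Q)$ over $a\in A(\FF_Q)$ is $O(Q^N)$.
\end{lemma}

\begin{proof}
The forms in $a+gV(\FF_Q)$ correspond bijectively to the effective divisors in
one ray class of degree $n$ modulo $D$. Each such class arises from the same
number of forms $a$, and the number $J$ of classes satisfies $J\gg Q^{M-1}$.
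Let $\chi$ be a ray class character that is nontrivial in degree zero. Weil's
Riemann hypothesis gives $\sum\Lambda_j\chi=O(Q^{j/2})$, and therefore
$\sum t_\sigma\chi=O(Q^{n/2})$. By Parseval's identity, the variance is
$O(Q^n/J)=O(Q^N)$.
\end{proof}

We abbreviate ``universally locally acyclic'' to ULA, and use the following
standard facts \cite[Th.~finitude, \S2]{SGA}.
\begin{itemize}
\item[(a)] If $U$ is a variety over $\kk$ and $X\to A_\kk\times U$ is smooth,
then the pullback to $X$ of any sheaf on $U$ is ULA over $A_\kk$.
\item[(b)] Being ULA is preserved by finite pushforward, by direct sums and by
direct summands. It can be checked on a smooth cover of the source.
\end{itemize}
Let $B\subset(A\times\bP^N)_\kk$ be the complement of the largest open set on
which $\cG$ is ULA over $A_\kk$, and let $B_a$ be its fiber over $a$.

\begin{proposition}\label{prop_lisse}
If $\dim B_a\le b$ for all $a\in A(\kk)$, then $R^i\pr_*\cG$ is lisse for
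$i>N+b+1$.
\end{proposition}

\begin{proof}
By constructibility, all fibers of $B$ have dimension at most $b$. Pull back to
a strictly henselian trait mapping to $A_\kk$. On each fiber, $\cG$ lies in
${}^pD^{\le N}$, because it is a sheaf on a variety of dimension $N$. Nearby
cycles are right exact for the perverse $t$-structure \cite[4.4.2]{BBD}, so the
complex of vanishing cycles also lies in ${}^pD^{\le N}$. Its support is proper
of dimension at most $b$. Hence its hypercohomology vanishes in degrees above
$N+b$ \cite[4.2.4]{BBD}. Thus all specialization maps of $R^i\pr_*\cG$ are
isomorphisms for $i>N+b+1$.
\end{proof}

For lisse sheaves, a bound on average implies a pointwise bound. This is a
standard consequence of \cite{Del}.

\begin{lemma}\label{lem_weights}
Let $U$ be smooth and geometrically connected over $\FF_q$. Let
$t_Q:U(\FF_Q)\to\mathbb C$ be a fixed finite linear combination of trace
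functions of mixed lisse sheaves. If the mean of $|t_Q|^2$ is $O(Q^w)$, then
$\max|t_Q|=O(Q^{w/2})$.
\end{lemma}

\begin{proof}
Write $t_Q=\sum\gamma_i\Tr(\Fr_Q\mid\cL_i)$, where the $\gamma_i$ are nonzero
and the $\cL_i$ are pairwise non-isomorphic irreducible lisse sheaves. Each
$\cL_i$ is pure \cite[3.4.1]{Del}. It suffices to show that the largest weight
$w'$ is at most $w$.

Let $t'_Q$ be the part of $t_Q$ of weight $w'$. By the trace formula and
\cite[3.3.1]{Del}, the mean of $Q^{-w'}|t'_Q|^2$ equals
\[
\sum_{i,j}\gamma_i\overline{\gamma_j}\,\Tr(\Fr_q^m\mid C_{ij})+o(1).
\]
Here $i,j$ run over the sheaves of weight $w'$, and $C_{ij}$ is the space of
geometric coinvariants of $\cL_i\otimes\cL_j^\vee$. This tensor product is
semisimple of weight zero. So the eigenvalues on $C_{ij}$ have absolute value
one, and the eigenvalue $1$ occurs once if $i=j$ and not at all otherwise. The
Ces\`aro mean in $m$ of the displayed expression is therefore
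$\sum|\gamma_i|^2>0$. But if $w'>w$, the hypothesis forces that expression to
tend to zero.
\end{proof}

Finally, we recall Bombieri's bound for the total degree of a zeta function.

\begin{theorem}\cite{Bom}\label{thm_bombieri}
Let $X\subset\bA^u$ be defined over $\FF_q$ by $v$ equations of degree at most
$d$. Then there are integers $m_j$ and complex numbers $\omega_j$ such that
$\#X(\FF_{q^m})=\sum_jm_j\omega_j^m$ for all $m\geq 1$, and
$\sum_j|m_j|\le(4d+9)^{u+v}$.
\end{theorem}

\section{Normal forms at a multiple root}\label{sec_normal}

Angle brackets denote rings of algebraic power series. These rings are
henselian, and they satisfy Weierstrass division and the implicit function
theorem \cite{Laf}. In this section $\cO$ is such a ring over $\kk$, with maximal
ideal $\mm$. We fix $e\ge1$ and a series
\[
H=\sum_jH_jt^j\in\cO\langle t\rangle,
\]
and denote its reduction modulo $\mm$ by $\overline H$. A \emph{change of
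coordinate} is a substitution $s=tu$, with $u$ a unit of $\cO\langle t\rangle$.

\begin{lemma}\label{lem_versal}
Assume that $\Delta:=e\overline H+t\overline H{}'$ has finite order $\nu$. Then,
after a change of coordinate,
\[
t^eH=s^e\Big(\overline H(s)+\sum_{0\le j<\nu}c_js^j\Big),
\]
where $c_j\in\mm$ and $c_j\equiv H_j-\overline H_j\pmod{\mm^2}$.
\end{lemma}

\begin{proof}
We must solve $\Psi=0$, where
\[
\Psi(u,c)=u^e\Big(\overline H(tu)+\sum_{j<\nu}c_j(tu)^j\Big)-H(t).
\]
First take $u=1+v$ with $v=\sum_{j<\nu}v_jt^j$, and regard the $v_j$ and $c_j$ as
indeterminates. The derivative $\Psi_u$ reduces to $\Delta$ modulo
$(\mm,v_j,c_j)$. So Weierstrass division gives $\Psi=\Psi_u^2\Gamma+R$, where $R$
is a polynomial in $t$ of degree less than $2\nu$.

Modulo $\mm$, the series $\Psi$, $\Gamma$ and $R$ vanish at $v=c=0$, and the
linear part of $R$ is the map
\[
(v,c)\longmapsto \Delta v+\sum_{j<\nu}c_jt^j\pmod{t^{2\nu}}.
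\]
This map is invertible. By the implicit function theorem, we can substitute
elements of $\mm$ for the $v_j$ and $c_j$ so that $R=0$. Then $\Gamma$ vanishes
modulo $\mm$. Taylor expansion gives
\[
\Psi(u+\Psi_uw,c)=\Psi_u^2\,\big(\Gamma+w+w^2\Theta(w)\big)
\]
for some algebraic series $\Theta$. The last factor has a zero
$w\in\mm\,\cO\langle t\rangle$, and this yields the required unit $u\equiv1$
modulo $\mm$. Finally, modulo $\mm^2$ the equation $\Psi=0$ reads
$H-\overline H\equiv\Delta(u-1)+\sum c_jt^j$, which gives the congruences.
\end{proof}

If $p\nmid e$ and $H_0$ is a unit, then $\nu=0$ and no parameter remains. If
$p\mid e$, then $\nu\ge1$. In the general such case, the single parameter can be
taken to be a scalar factor.

\begin{lemma}\label{lem_ordinary}
Assume that $p\mid e$ and that $H_0,H_1$ are units. Then, after a change of
coordinate,
\[
t^eH=\kappa\,\frac{s^e}{1+s},\qquad\text{where }\ \kappa=H_0\,(-H_0/H_1)^e.
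\]
Moreover, $d\kappa/\kappa=dH_0/H_0$.
\end{lemma}

\begin{proof}
Put $\gamma=H_1/H_0$ and try $s=-\gamma t(1+tv)$. The required identity becomes
\[
(H/H_0)(1-\gamma t-\gamma t^2v)-(1+tv)^e=0.
\]
Since $p\mid e$, the left side is divisible by $t^2$. The quotient is a
polynomial in $v$ over $\cO\langle t\rangle$ whose derivative is the unit
$-\gamma H/H_0$. Its reduction therefore has a simple root in $\kk$, and this
root lifts by Hensel's lemma. The last assertion holds because $\kappa/H_0$ is a
$p$-th power.
\end{proof}

\begin{lemma}\label{lem_inertia}
Let $p\mid e$. The wild inertia group $P$ of the splitting field of
$s^e-z(1+s)$ over the fraction field of $\kk\langle z\rangle$ is an elementary
abelian $p$-group.
\end{lemma}

\begin{proof}
The polynomial is separable, and its roots have valuation $1/e$. Write
$e=p^je'$ with $p\nmid e'$. Let $s$ be a root and let $\sigma\in P$. Then
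$\sigma(s)=s(1+\eta)$ with $\eta$ of positive valuation, and
\[
(1+\eta)^e-1=\frac{s\eta}{1+s}.
\]
Comparing valuations, either $\eta=0$ or $\eta$ has valuation exactly
$1/(e(p^j-1))$. The group $P$ acts trivially on the graded pieces of the
valuation filtration. So sending $\sigma$ to the class of $\eta$ in the graded
piece of this degree is a homomorphism $P\to(\kk,+)$, and its kernel fixes $s$.
Taking all roots together embeds $P$ in $\kk^e$.
\end{proof}

\section{The non-acyclic locus}\label{sec_locus}

This section proves the geometric statement behind Theorem~\ref{thm_main}.

\begin{theorem}\label{thm_locus}
If $N\ge4$, then $\dim B_a\le\frac34(N-1)$ for every $a\in A(\kk)$.
\end{theorem}

We work over $\kk$ and fix $a$. We identify forms with polynomials in a
coordinate $X$ on $\bP^1$ whose pole lies outside $D$. Hermite interpolation is
used repeatedly: $V$ surjects onto the space of jets along any effective divisor
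of degree at most $N$. We begin with the affine part of $B_a$.

\begin{lemma}\label{lem_affine}
We have $\dim(B_a\cap\{\lambda\ne0\})\le\lceil N/p\rceil$.
\end{lemma}

\begin{proof}
Let $f\in a+gV$ have exactly $j$ distinct roots. Consider the smooth variety of
nonzero forms of degree $n$ with ordered roots. At any ordering of $f$, the
image of its tangent space in $V_n$ is $(f/\operatorname{rad}f)V_j$. If
$j\ge M-1$, this space surjects onto $V_n/gV$, since $f$ is coprime to $g$. The
cover defining $\cG$ is then smooth over $A$ above this point, and so the point
is not in $B$.

It remains to bound the locus where $j\le M-2$. Consider the generic member of an
irreducible component of this locus. Choose the pole of $X$ not to be one of its
roots, and write it as
\[
f=\gamma\prod_{i=1}^j(X-x_i)^{d_i}\qquad\text{over }L=\kk(\gamma,x_1,\dots,x_j).
\]
Let $\partial$ be a $\kk$-derivation of $L$. Then $g$ divides $\partial f$.
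Hence $g$ divides the numerator of
\[
\frac{\partial f}{f}=\frac{\partial\gamma}{\gamma}
-\sum_i\frac{d_i\,\partial x_i}{X-x_i}.
\]
This numerator has degree at most $j<M$, so it vanishes. It follows that
$\Omega_{L/\kk}$ is spanned by the $dx_i$ with $p\mid d_i$. Therefore $L$ is
algebraic over the field generated by these $x_i$.

If there are fewer than $\lceil N/p\rceil$ such roots, we are done. Otherwise,
choose $\lceil N/p\rceil$ of them. Then $f$ is the only element of $a+gV_L$
vanishing to order at least $p$ at each chosen root. So $f$ is defined over the
field they generate, and $L$ is algebraic over that field.
\end{proof}

We now turn to the hyperplane $\lambda=0$. For $\alpha\in D$ put $t=X-\alpha$,
and expand
\[
\frac{gh}{a}=t^{e_\alpha}\sum_{j\ge0}H_{\alpha,j}(h)\,t^j.
\]
For each $\nu$, the linear forms $H_{\alpha,0},\dots,H_{\alpha,\nu-1}$ are
coordinates on the jets of $h$ along the divisor $\nu\alpha$. We call $\alpha$
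\emph{ordinary} for $h$ if
\[
p\mid e_\alpha\qquad\text{and}\qquad H_{\alpha,0}(h)\,H_{\alpha,1}(h)\ne0.
\]
Let $\nu_\alpha(h)\le\infty$ be the least $j$ with
$(e_\alpha+j)H_{\alpha,j}(h)\ne0$. For $h\ne0$, define the \emph{exceptional
divisor}
\[
E(h)=\sum_{\substack{\alpha\in D\\ \text{not ordinary}}}\nu_\alpha(h)\,\alpha
\ +\sum_{\substack{\beta\notin D\\ \ord_\beta h\ge2}}(\ord_\beta h)\,\beta,
\]
whose degree may be infinite.

\begin{lemma}\label{lem_E}
For $1\le K\le N$, the set $\{h \mid \deg E(h)\ge K\}$ lies in a closed subset of
$V$ of codimension at least $(K-1)/3$.
\end{lemma}

\begin{proof}
Given such an $h$, choose $E'\le E(h)$ of degree $K$ in which all points but at
most one have the same multiplicity as in $E(h)$. Consider a point of
multiplicity $\nu\ge1$ in $E'$.

Suppose that it is a point $\alpha\in D$. Of two consecutive integers, at least
one is prime to $p$. So at least $\lfloor\nu/2\rfloor$ of
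$H_{\alpha,0},\dots,H_{\alpha,\nu-1}$ vanish at $h$. If moreover
$\nu_\alpha(h)=1$, then $H_{\alpha,0}(h)=0$, since otherwise $\alpha$ would be
ordinary. Suppose instead that the point lies outside $D$. Then it imposes $\nu$
conditions, from which we subtract one because its position can vary.

Thus a point of full multiplicity contributes at least $\nu/3$ conditions, and
the remaining point contributes at least $(\nu-1)/3$. For fixed $E'$ the linear
conditions are independent, because $\deg E'\le N$. There are only finitely many
patterns of multiplicities and vanishing coordinates, so the lemma follows.
\end{proof}

The ordinary points do not appear in $E(h)$, and there may be many more than $N$
of them. The next result shows how they can obstruct local acyclicity.

\begin{proposition}\label{prop_local}
There are an integer $r\ge1$ and finite sets $\Xi\subset\kk^*$ and
$\mathcal D\subset\mathbb Z_{>0}$ with the following property. Suppose that
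$[h:0]\in B_a$ and $\deg E(h)\le N$. Then there are a nonempty set $I$ of points
ordinary for $h$, an integer $d\in\mathcal D$, and elements $x_\alpha\in\kk^*$,
$\xi_\alpha\in\Xi$ for $\alpha\in I$, such that
\begin{equation}\label{eq_x}
x_\alpha^r=\xi_\alpha\,H_{\alpha,0}(h)^{(e_\alpha+1)d-r}\,
H_{\alpha,1}(h)^{-e_\alpha d}
\end{equation}
and
\begin{equation}\label{eq_rel}
\sum_{\alpha\in I}x_\alpha\,v(\alpha)=0
\qquad\text{for all $v\in V$ vanishing on $E(h)$.}
\end{equation}
\end{proposition}

\begin{proof}
By fact (b), we may work on the affine cone $A\times((V\times\bA^1)\setminus0)$.
Let $\cO$ be its henselian local ring at $(a,h,0)$. Over $\cO$, the divisor of
the universal form splits into pieces $Z_\beta$, one for each zero $\beta$ of
$gh$. Let $Y_\beta$ be the finite $\cO$-scheme of decompositions of $Z_\beta$
into an ordered sum of sections. It does not depend on a choice of local
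coordinate at $\beta$. Let $\cG_\beta$ be the pushforward of $\Ql$ from
$Y_\beta$. The scheme of orderings of all roots is a disjoint union of copies of
$\prod_\beta Y_\beta$. So, on $\{\lambda\ne0\}$, the sheaf $\cG$ is a direct sum
of copies of $\bigotimes_\beta\cG_\beta$.

\smallskip
\emph{Step 1: points that are not ordinary.}
A simple zero $\beta\notin D$ contributes the constant sheaf. At a multiple zero
$\beta\notin D$, the sheaf $\cG_\beta$ is pulled back by the coefficients of the
Weierstrass polynomial of $Z_\beta$. In the $V$-directions, the differentials of
these coefficients are coordinates on the jets along $(\ord_\beta h)\beta$.

At $\alpha\in D$, the piece $Z_\alpha$ has equation
$t^{e_\alpha}H+\lambda=0$, where $H=\sum H_{\alpha,j}t^j$ is now formed over
$\cO$. Suppose that $\alpha$ is not ordinary. By Lemma~\ref{lem_versal}, the
sheaf $\cG_\alpha$ is pulled back by $\lambda$ and $\nu_\alpha(h)$ further
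functions. In the $V$-directions, their differentials are the $H_{\alpha,j}$ with
$j<\nu_\alpha(h)$.

Altogether, these factors are pulled back by $(\lambda,c_1,\dots,c_K)$, where
$K=\deg E(h)$. The restrictions $dc_1|_V,\dots,dc_K|_V$ are independent, since
$K\le N$. Their common kernel is the space of forms vanishing on $E(h)$.

\smallskip
\emph{Step 2: ordinary points.}
Let $\alpha$ be ordinary. By Lemma~\ref{lem_ordinary}, the piece $Z_\alpha$ has
equation
\[
s^{e_\alpha}=z(1+s),\qquad z=-\lambda/\kappa_\alpha .
\]
Thus, on $\{\lambda\neq0\}$, the sheaf $\cG_\alpha$ is pulled back by $z$ from a
representation of the Galois group in Lemma~\ref{lem_inertia}. Choose $r$ prime
to $p$ and divisible by the orders of the tame quotients of these groups, for all
$e_\alpha$ divisible by $p$. After adjoining $z^{1/r}$, each representation is a
sum of characters of order dividing $p$. By Artin--Schreier theory, each of
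these characters is an Artin--Schreier sheaf $\cL_\psi(R(z^{-1/r}))$, where the
polynomial $R$ is zero or has degree prime to $p$. We fix these finitely many
polynomials, which do not depend on $h$.

Pull back along the finite cover $\lambda=-y^r$, and choose units
$\theta_\alpha\in\cO$ with $\theta_\alpha^r=\kappa_\alpha$. The tensor product of
the ordinary factors becomes a direct sum of sheaves
\[
\cL_\psi\Big(\sum_{\alpha}R_\alpha(\theta_\alpha/y)\Big).
\]
If some $R_\alpha$ is nonzero, let $d$ be the largest degree that occurs, and let
$I$ be the set of $\alpha$ at which it occurs. Then the argument of $\cL_\psi$ is
$\Phi/y^d$, where $\Phi$ is regular and
\[
\Phi|_{y=0}=\sum_{\alpha\in I}\zeta_\alpha\theta_\alpha^d.
\]
Here $\zeta_\alpha$ is the leading coefficient of $R_\alpha$. By the last
assertion of Lemma~\ref{lem_ordinary}, at the closed point we have
\begin{equation}\label{eq_dPhi}
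d\Phi|_V(v)=\frac dr\sum_{\alpha\in I}x_\alpha\,v(\alpha),
\qquad x_\alpha:=\frac{\zeta_\alpha\theta_\alpha^d}{h(\alpha)},
\end{equation}
and $d/r\ne0$ in $\kk$. For our fixed $a$, the value $h(\alpha)$ is a fixed
nonzero multiple of $H_{\alpha,0}(h)$. So the formula for $\kappa_\alpha$ gives
\eqref{eq_x}, with $d$ and $\xi_\alpha$ in finite sets independent of $h$.

\smallskip
\emph{Step 3: local acyclicity.}
Assume that \eqref{eq_rel} fails for every summand in which some $R_\alpha$ is
nonzero. For such a summand, \eqref{eq_dPhi} shows that $d\Phi|_V$ is independent
of the $dc_i|_V$. Hence the projection to $A$, together with
$(y,c_1,\dots,c_K,\Phi)$, defines a smooth morphism on an \'etale neighborhood of
our point. The corresponding summand of the pullback of $\cG$ is pulled back by
$(y,c_1,\dots,c_K,\Phi)$ from a sheaf on an \'etale neighborhood in
$\bA^{K+2}$. By fact (a), it is ULA over $A$. If all the $R_\alpha$ vanish, the
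same argument applies without $\Phi$.

Finally, $\cG$ is a direct summand of the pushforward of its pullback along
$\lambda=-y^r$. So $\cG$ is ULA near our point, contrary to $[h:0]\in B_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_locus}]
For $N\ge4$ we have $\lceil N/2\rceil\le\frac34(N-1)$. By
Lemma~\ref{lem_affine}, it remains to treat $B_a\cap\{\lambda=0\}$. Let
$W\subset V$ be the affine cone over one of its irreducible components, and let
$\delta$ be the codimension of $W$. We must show that $4\delta+1\ge N$. Suppose
that $N\ge4\delta+2$. Since $N\geq 4$, we then also have $N\ge2\delta+4$.

By Lemma~\ref{lem_E}, a general $h\in W$ has $\deg E(h)\le3\delta+1$.
Proposition~\ref{prop_local} applies to such an $h$. On a Zariski dense subset of
$W$, the data $I,d,(\xi_\alpha)$ and $K=\deg E(h)$ are constant. Let $g_I$ be $g$
with its factors at the points of $I$ removed. For $h$ in this dense subset, we
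have $H_{\alpha,0}(h)H_{\alpha,1}(h)\ne0$ for all $\alpha\in I$. Moreover, there
are elements $x_\alpha$ satisfying \eqref{eq_x} and a nonzero form $\rho\in V_K$,
namely an equation of $E(h)$, such that
\begin{equation}\label{eq_rho}
\rho\mid(g_Ih)^K,\qquad
\sum_{\alpha\in I}x_\alpha\rho(\alpha)\,v(\alpha)=0
\quad\text{for all }v\in V_{N-1-K}.
\end{equation}
These conditions on $h$ are constructible. Hence they also hold for the generic
point $h$ of $W$, with $x_\alpha$ and $\rho$ defined over a finite extension $L$
of $\kk(W)$. Each $x_\alpha\rho(\alpha)$ is nonzero, so interpolation gives
\[
|I|\ge N-K+1\ge N-3\delta\ge\delta+2.
\]

We claim that, for some $\alpha\in I$, the intersection
$W\cap\{H_{\alpha,1}=0\}$ is not contained in $\{H_{\alpha,0}=0\}$. Otherwise,
intersect $W$ with $\delta+1$ of the hyperplanes $\{H_{\alpha,1}=0\}$. The result
is a nonempty cone of codimension at most $2\delta+1$ in $V$. But $2\delta+2$
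independent linear forms vanish on it, which is impossible.

Fix such an $\alpha$, and a component $Z$ of $W\cap\{H_{\alpha,1}=0\}$ on which
$H_{\alpha,0}$ does not vanish identically. Then $Z$ has codimension $\delta+1$
in $V$. Choose a valuation ring of $L$ dominating the local ring of $W$ along
$Z$. Scale $\rho$ so that its coefficients are integral and one of them is a
unit. The value $(g_Ih)(\alpha)$ is a unit, so Gauss's lemma and \eqref{eq_rho}
show that $\rho(\alpha)$ is a unit. By \eqref{eq_x}, the element
$x_\alpha\rho(\alpha)$ therefore has a pole.

Let $I'$ be the set of $\beta\in I$ for which $x_\beta\rho(\beta)$ has a pole.
If $|I'|\le N-K$, there is a form $v\in V_{N-1-K}(\kk)$ which vanishes on
$I'\setminus\{\alpha\}$ and not at $\alpha$. Then exactly one term of the sum in
\eqref{eq_rho} has a pole, which is absurd. Hence
\[
|I'|\ge N-K+1\ge\delta+2.
\]
For each $\beta\in I'$, equation \eqref{eq_x} shows that $H_{\beta,0}$ or
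$H_{\beta,1}$ vanishes on $Z$. Choose $\delta+2$ points of $I'$. Since
$2(\delta+2)\le N$, the corresponding linear forms are independent. So $Z$ has
codimension at least $\delta+2$, a contradiction.
\end{proof}

\section{Proofs of the main results}\label{sec_proofs}

We first compare two progressions over large extensions of $\FF_q$.

\begin{proposition}\label{prop_large}
For $a,a'\in A(\FF_q)$ and $\sigma\in S_n$,
\[
S_\sigma(a;Q)-S_\sigma(a';Q)=O\big(Q^{(7N+3)/8}\big).
\]
\end{proposition}

\begin{proof}
For $N\le3$, the trivial bound $O(Q^N)$ suffices. Let $N\ge4$ and put
$w=(7N+3)/4$. By Theorem~\ref{thm_locus} and Proposition~\ref{prop_lisse}, the
sheaves $R^i\pr_*\cG$ with $i>w$ are lisse. So are their eigensheaves under
$\sigma$.

The terms of \eqref{eq_trace} with $i\le w$ are $O(Q^{w/2})$, uniformly on
$A(\FF_Q)$. Let $S^+(a;Q)$ be the sum of the remaining terms. By
Lemma~\ref{lem_variance}, the difference $S^+(a;Q)-S^+(a';Q)$ has mean square
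$O(Q^w)$ on $(A\times A)(\FF_Q)$. By Lemma~\ref{lem_weights}, it is
$O(Q^{w/2})$ at every point.
\end{proof}

Next we control the implied constant. For a progression $\cP$, write $\cP(Q)$ for
the set \eqref{eq_prog} formed over $\FF_Q$.

\begin{lemma}\label{lem_count}
For $F\in\{\Lambda,\mu,\tau_k\}$, there are integers $m_j$ and complex numbers
$\omega_j$ such that
\[
\sum_{f\in\cP(q^m)}F(f)=\sum_jm_j\omega_j^m\qquad\text{for all }m\ge1.
\]
Here $\sum|m_j|\le n(n+1)17^{7n}$ for $\Lambda$ and $\mu$, and
$\sum|m_j|\le C_k^n$ for $\tau_k$, with $C_k$ depending only on $k$.
\end{lemma}

\begin{proof}
Let $u$ be monic of degree $j\ge1$. For $\epsilon\in\{0,1\}$, let $U_\epsilon(u)$
be the number of polynomials $x$ of degree less than $j$, coprime to $u$, whose
coefficient of $T^{j-1}$ is $\epsilon$. Then
\[
\mu(u)=U_0(u)-U_1(u).
\]
To see this, apply M\"obius inversion to the coprimality condition. Among the
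multiples of a proper divisor of $u$, the coefficient of $T^{j-1}$ is
equidistributed. So only the divisor $u$ contributes, through $x=0$.

Let $X_{j,\epsilon}$ be the variety of tuples $(u,v,x,x',w)$ such that $u$ and
$v$ are monic of degrees $j$ and $n-j$, the polynomials $x,x',w$ have degree less
than $j$, and
\[
uv\in\cP,\qquad xx'-uw=1,\qquad [T^{j-1}]\,x=\epsilon.
\]
It is defined in $n+3j\le4n$ variables by $(n-N)+2j+1\le3n$ equations of degree
at most two. Since $\Lambda(f)=-\sum_{u\mid f}\mu(u)\deg u$, we have
\[
\sum_{f\in\cP(Q)}\Lambda(f)
=-\sum_{j=1}^nj\,\big(\#X_{j,0}(\FF_Q)-\#X_{j,1}(\FF_Q)\big).
\]
Similarly, the sum of $\mu$ over $\cP(Q)$ is
$\#X_{n,0}(\FF_Q)-\#X_{n,1}(\FF_Q)$. Theorem~\ref{thm_bombieri} now gives the
first bound.

For $\tau_k$, there are at most $2^{n+k}$ choices for the degrees of the $k$
factors. For each choice, take as variables the coefficients of the factors and
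of their partial products. This gives $O(kn)$ equations of degree at most two in
$O(kn)$ variables, and Theorem~\ref{thm_bombieri} applies again.
\end{proof}

The next lemma allows us to pass from $\Lambda$ to primes.

\begin{lemma}\label{lem_powers}
For each prime $l$ dividing $n$, at most $2^nq^{(N+1)/2}$ monic polynomials $u$
satisfy $u^l\in\cP$.
\end{lemma}

\begin{proof}
Suppose that $l=p$. Let $G_1$ be the monic polynomial of least degree with
$G\mid G_1^p$. The difference of two solutions is divisible by $G_1$, and it has
degree less than $(\deg G+N)/p$. So there are at most $q^{\lceil N/p\rceil}$
solutions.

Suppose that $l\ne p$. Then $u$ has at most $l$ possible residues modulo each
prime power dividing $G$. If $G$ has at least $n/l$ distinct prime factors, the
residues modulo $n/l$ of them determine $u$, and there are at most
$l^{n/l}\le2^n$ solutions. Otherwise, $u$ lies in one of at most $l^{n/l}$
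classes modulo $G$. Its first $n-\deg G-N$ coefficients after the leading one
(or all of them, if there are fewer) are also determined. So each class contains
at most $q^{\max(0,\,n/l-n+N)}\le q^{N/2}$ solutions.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_main} and \ref{thm_other}]
Put $R=q^{(7N+3)/8}$, and let $F\in\{\Lambda,\mu,\tau_k\}$. Let $\cP'$ be another
progression with the same degree, modulus and dimension as $\cP$. By
Lemma~\ref{lem_count},
\[
\sum_{f\in\cP(q^m)}F(f)-\sum_{f\in\cP'(q^m)}F(f)=\sum_jm_j\omega_j^m,
\]
where we may assume that the $\omega_j$ are distinct and the $m_j$ are nonzero.
By Proposition~\ref{prop_large}, this sequence is $O(R^m)$. Its generating series
therefore has no pole of absolute value less than $1/R$. Hence $|\omega_j|\le R$
for all $j$, and for $m=1$ the difference is at most $R\sum|m_j|$ in absolute
value.

The progressions $\cP'$ partition the monic polynomials of degree $n$ coprime to
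$G$ into $q^{n-N}\varphi(G)/|G|$ sets. Averaging over them gives
\begin{equation}\label{eq_avg}
\Big|\sum_{f\in\cP}F(f)-\frac{q^{N-n}|G|}{\varphi(G)}\sum_fF(f)\Big|\le 2B_FR,
\end{equation}
where the second sum is over these coprime polynomials and $B_F$ is the bound in
Lemma~\ref{lem_count}. For $F=\tau_k$, this is the assertion of
Theorem~\ref{thm_other}.

For $F=\mu$, the second sum is the coefficient of $z^n$ in
$(1-qz)\prod_{P\mid G}(1-z^{\deg P})^{-1}$. Its absolute value is at most
$2q\cdot4^n\le2\cdot4^nR$. This completes the proof of Theorem~\ref{thm_other}.

For $F=\Lambda$, the second sum differs from $q^n$ by at most $n$. By
Lemma~\ref{lem_powers}, proper prime powers contribute at most $n^22^nR$ to the
first sum. Dividing \eqref{eq_avg} by $n$, we find that the left side of
\eqref{eq_main} is at most
\[
\big(2(n+1)17^{7n}+1+n2^n\big)R\le2^{31n}R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_level}]
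Take $N=n-\deg G\ge\varepsilon n$. Then
$2^{31n}\le q^{\varepsilon n/16}\le q^{N/16}$, and the first estimate follows from
\eqref{eq_main}. The moduli of any one degree contribute at most
$q^{3/8}q^{n-N/16}$ to the sum, and at most $n$ degrees occur.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_linnik}]
Take $N=n-\deg G$. The hypothesis says that $N-3\ge\eta n$. Hence
$q^{(N-3)/8}\ge2^{32n}>n2^{31n}$, and the main term in \eqref{eq_main} exceeds the
error term.
\end{proof}

\section{Examples in characteristic two}

\begin{ex}
Let $p=2$, let $G$ be the square of a squarefree polynomial, and let
$N=n-\deg G\geq 2$. For general $h$, every root of $G$ is ordinary. The
substitution $s=zw$ turns $s^2=z(1+s)$ into $w^2+w=1/z$. So the characters in the
proof of Proposition~\ref{prop_local} are
\[
\cL_\psi\Big(\frac1\lambda\sum_{\alpha\in I}
\frac{H_{\alpha,0}^3}{H_{\alpha,1}^2}\Big),
\]
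where $I$ runs over the sets of roots of $G$. They depend on the residue class.
The poles along $H_{\alpha,1}=0$ are the ones used in the proof of
Theorem~\ref{thm_locus}.
\end{ex}

\begin{ex}
Theorem~\ref{thm_main} saves a power of $q$ exactly when $N\ge4$. This threshold
cannot be lowered (compare \cite{BBR}). For even $q$, the progression
\[
\{T^8+h_2T^2+h_1T+h_0\}
\]
has dimension three and contains no irreducible polynomial. If $h_1=0$, the
polynomial is a square. Otherwise its roots form a three-dimensional affine space
over $\FF_2$, on which Frobenius acts by an affine map. No such map has order
eight.
\end{ex}

\begin{remark}
We do not claim that the exponent $7/8$ is optimal, and we have not tried to
minimize the constant $2^{31}$. Because of that constant,
Theorem~\ref{thm_main} gives no information for small $q$. It also does not
provide a single $q$ that works for all $\varepsilon$.
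\end{remark}

\end{document}
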